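\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newcommand{\bbz}{\mathbb{Z}}
\newcommand{\bbq}{\mathbb{Q}}
\newcommand{\bbr}{\mathbb{R}}
\newcommand{\bbc}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\ord}{\operatorname{ord}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}[theorem]{Remark}

\begin{document}

\title[Higher moments of the number of integral points]{Higher moments of the number of integral points on elliptic curves}
\author{Claude}
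\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the third, fourth and fifth moments of the number of $S$-integral points on elliptic curves over a number field, ordered by height, are bounded. The same holds for every moment of order at most $5.78$. The previous record, due to Alp\"oge and Ho, was $\log_2 5=2.32\ldots$. We also bound moments for Mordell curves and for curves with a marked point of order two or three, families which their method left open. The main step is to show that the heights of the $S$-integral points on a curve of rank $r$ occupy a number of dyadic intervals which grows only like $r\log r$. This is done by running Roth's method, in about $r$ variables, over the field generated by the halves of all rational points.
\end{abstract}

\maketitle

\section{Introduction}

Let $\cE$ be a Weierstrass equation with integer coefficients and discriminant $\Delta\neq0$, and let $r$ be the rank of the elliptic curve it defines. By the theorems of Mordell and Siegel, the set $\cE(\bbz)$ of integral solutions is finite. Lang conjectured that $|\cE(\bbz)|\le C^{1+r}$ when $\cE$ is minimal. Silverman \cite{Sil87} and Hindry and Silverman \cite{HS88} obtained bounds of this shape, with a large constant $C$ depending on the bad reduction. Helfgott and Venkatesh \cite{HV06} brought in sphere packing and reached a small base:
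\begin{equation}\label{HV}
|\cE(\bbz)|\ll C^{\omega(\Delta)}(\log|\Delta|)^2(1.33)^r .
\end{equation}

A typical curve is expected to have no integral points, and all moments of $|\cE(\bbz)|$ are expected to tend to zero when the curves are ordered by height. Already their boundedness is difficult, because one has to control the rare curves with many points. Alp\"oge \cite{Alp14} bounded the moments of order less than $\log_35=1.46\ldots$. Alp\"oge and Ho \cite{AH} bounded those of order at most $\log_25=2.32\ldots$, over any number field. Both results combine a bound exponential in $r$ with the boundedness of the average of $5^r$, which comes from the work of Bhargava, Shankar and Wang on $5$-Selmer groups \cite{BS13,BSW26}. As explained in \cite{AH}, the bound \eqref{HV} cannot be used in this way, since its first two factors diverge on average. The third moment has remained open.

In this paper we bound the third, fourth and fifth moments. Let $K$ be a number field. Let $\cF_K(T)$ be the set of equations
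\[
y^2=x^3+Ax+B,\qquad A,B\in\cO_K,\qquad 4A^3+27B^2\ne0,
\]
taken modulo $(A,B)\sim(u^4A,u^6B)$ for $u\in\cO_K^\times$, such that
\[
H(A,B):=\prod_{\sigma:K\to\bbc}\max\{|\sigma A|^{1/4},|\sigma B|^{1/6}\}\le T .
\]
Throughout, $\beta=1.3208\ldots$ is the Kabatiansky--Levenshtein constant for the angle $\pi/3$, recalled in Section~\ref{sec:codes}.

\begin{theorem}\label{main}
Let $K$ be a number field and let
\[
0<k<\frac{\log5}{\log\beta}=5.78\ldots.
\]
There is a constant $C=C(K,k)$ such that, for every finite set $S$ of places of $K$ containing the archimedean ones,
\[
\limsup_{T\to\infty}\frac1{|\cF_K(T)|}\sum_{\cE\in\cF_K(T)}|\cE(\cO_S)|^k\le C^{|S|}.
\]
\end{theorem}

\begin{corollary}
The equations with at least $n$ solutions in $\cO_S$ have upper density $O_{K,S}(n^{-5.78})$.
\end{corollary}
\begin{proof}
Apply Markov's inequality with $k=5.78$.
\end{proof}

Our method also applies to thinner families over $\bbq$. In the next theorem the coefficients are integers, the discriminant is non-zero, and equations are ordered by the maximum of $|a_i|^{12/i}$ over all the coefficients displayed.

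\begin{theorem}\label{families}
Let $S$ be a finite set of places of $\bbq$ containing $\infty$. In each of the following families, the average of $|\cE(\bbz_S)|^k$ is bounded for positive $k$ in the range indicated.
\[
\begin{array}{lll}
\cF_1: & y^2+a_3y=x^3+a_2x^2+a_4x, & k\le3.94,\\[2pt]
\cF_2: & y^2+a_1xy+a_3y=(x-a_2)(x-a_2')(x-a_2''),\quad a_2+a_2'+a_2''=0, & k\le2.49,\\[2pt]
\mathcal M: & y^2=x^3+a_6, & k\le 2.49,\\[2pt]
\cF_1(2): & y^2=x^3+a_2x^2+a_4x, & k\le2.49,\\[2pt]
\cF_1(3): & y^2+a_1xy+a_3y=x^3, & k\le1.37.
\end{array}
\]
\end{theorem}

For $\cF_1$ and $\cF_2$ the ranges in \cite{AH} are $k\le\log_23$ and $k\le1$. The last three families are singled out in \cite{AH} as cases to which the averaging there does not apply directly, because their discriminants have square factors.

Theorem~\ref{main} is deduced from a bound for a single curve. For a Weierstrass equation $\cE$ over $\cO_K$, let $w(\cE)$ be the number of primes $\fp$ at which $\cE$ is not minimal or the Tamagawa number exceeds $1$. Every such prime satisfies $\fp^2\mid\Delta$.

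\begin{theorem}\label{pointwise}
Let $\epsilon>0$. There is a constant $C=C(K,\epsilon)$ such that, for every Weierstrass equation $\cE$ over $\cO_K$ defining an elliptic curve of rank $r$, and every $S$ as in Theorem~\ref{main},
\[
|\cE(\cO_S)|\le C^{|S|+w(\cE)}(\beta+\epsilon)^r .
\]
\end{theorem}

\begin{rmk}
We do not prove that all moments are bounded, nor that any moment tends to zero. The first statement would imply $|\cE(\bbz)|\ll_\epsilon H^\epsilon$ for every curve. Our argument gives the range $k<\log n/\log\beta$ as soon as $n^r$ has bounded average, and any improvement of the Kabatiansky--Levenshtein exponent near $\pi/3$ lowers $\beta$ accordingly.
\end{rmk}

We now describe the proof. We attach to each point $P$ a quantity $\ell(P)$, a majorant of the canonical height up to a constant, and sort the integral points into shells $t\le\ell(P)\le(1+\delta)t$. After a further subdivision according to local behaviour, the points of a shell repel one another in the Mordell--Weil lattice. Hence each shell contains about $\beta^r$ points at most. This gap principle, and the subdivision it requires, come from \cite{Sil87,GS95,HV06}. We arrange them so that primes with trivial component group cost nothing.

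The real issue is the number of non-empty shells. In \cite{HV06} it is controlled by linear forms in logarithms, at the price of the factor $(\log|\Delta|)^2$. Uniform bounds, as in \cite{Sil87,Alp14}, come from Roth's theorem. There one first fixes the class of the point modulo $nE(K)$ for some $n\geq2$, so that the algebraic number being approximated is fixed, and this costs a factor $n^r$.

We do not fix the class. We write $P=2Q$ over the field $L$ generated by the halves of all points of $E(K)$. At each place of $L$ above $S$, the number $x(Q)$ approximates one of the four branch points of $x$, but which one depends on $P$ and on the place. The auxiliary polynomial in $m$ variables must therefore vanish at about $4^r$ points of $(\mathbb P^1)^m$. Each of them uses up a proportion of the coefficients which is exponentially small in $m$; this is the familiar source of the logarithmic dependence on the degree in quantitative forms of Roth's theorem \cite{BP88}. So $m\asymp r$ variables are enough. Evertse's sharp form of Roth's lemma \cite{Eve95} then leaves $O(m\log m)$ shells.

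\section{Notations}

We fix a number field $K$. For a place $v$, the absolute value $|\cdot|_v$ extends one of the usual absolute values of $\bbq$, and $n_v=[K_v:\bbq_v]/[K:\bbq]$. The same conventions are used for extensions of $K$. The house of an algebraic number is the largest modulus of its complex conjugates. The constants $c_1,c_2$ and all implied constants depend only on $K$, unless subscripts indicate otherwise.

Let $h$ be the absolute logarithmic Weil height. For a point $P$ on a Weierstrass equation we put
\[
h(P)=h(x(P)),\qquad \hat h(P)=\frac12\lim_{n\to\infty}\frac{h(2^nP)}{4^n}.
\]
Let $\lambda_v$ be the N\'eron local height, normalized as in \cite[Chapter~VI]{Sil94}. It is independent of the equation, and $\hat h(P)=\sum_vn_v\lambda_v(P)$ for $P\neq O$.

We choose integral ideals representing the ideal classes of $K$. The set $S_0$ consists of the archimedean places and the primes dividing $6$ or one of these ideals. For $0\ne a\in\cO_K$, we write $\omega_2(a)$ for the number of primes $\fp$ with $\fp^2\mid a$.

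\section{Preliminary lemmas}\label{sec:prelim}

Our first task is to choose a convenient equation. For $(A,B)\in K^2\setminus\{0\}$ put
\[
\fa(A,B)=\prod_\fp\fp^{\min\{\lfloor\ord_\fp(A)/4\rfloor,\lfloor\ord_\fp(B)/6\rfloor\}},
\]
so that $\fa(u^4A,u^6B)=u\,\fa(A,B)$.

\begin{lemma}\label{model}
Every elliptic curve $E/K$ has an equation $y^2=f(x)=x^3+Ax+B$ over $\cO_K$ with the following properties.
\begin{enumerate}
\item It is minimal outside $S_0$. At the primes of $S_0$, the order of its discriminant exceeds the minimal one by $O(1)$.
\item The numbers $\log\max\{|A|_v^3,|B|_v^2\}$, for $v\mid\infty$, differ from one another by $O(1)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Rescale any short equation so that $\fa(A,B)$ is one of the chosen ideals. A minimal equation at $\fp$ yields a $\fp$-integral short equation whose discriminant is $6^{12}$ times larger, and (1) follows. By Dirichlet's unit theorem, a further rescaling by a unit gives (2).
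\end{proof}

From now on $E$ is given by such an equation, with discriminant $\Delta$, invariant $j$ and rank $r$. For $v\mid\infty$, identify $E(\bbc)$ with $\bbc/(\bbz+\bbz\tau_v)$, where $\tau_v$ is in the standard fundamental domain. Let $\|P\|_v$ be the distance from $P$ to $O$ on this torus. For $P\in E(K)\setminus\{O\}$ define
\begin{align*}
\kappa_v&=\tfrac1{12}\log|\Delta|_v^{-1}, & \ell_v(P)&=\kappa_v+\tfrac12\log^+|x(P)|_v &&(v\nmid\infty),\\
\kappa_v&=\tfrac\pi6\operatorname{Im}\tau_v, & \ell_v(P)&=\kappa_v+\log^+\|P\|_v^{-1} &&(v\mid\infty),
\end{align*}
and
\[
\kappa=\sum_vn_v\kappa_v,\qquad \ell(P)=\sum_vn_v\ell_v(P).
\]
All terms are non-negative, and $\ell(P)\ge\kappa\ge\pi\sqrt3/12$.

For $v\mid\infty$ we have $12\kappa_v=\log^+|j|_v+O(1)$ and $\max\{|\Delta|_v,|j\Delta|_v\}\asymp\max\{|A|_v^3,|B|_v^2\}$. For $v\nmid\infty$ we have $\log^+|j|_v\le12\kappa_v$. The product formula and Lemma~\ref{model}(2) therefore give
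\begin{equation}\label{size}
h(j)\le12\kappa+O(1),\qquad \log\max\{|A|_v^3,|B|_v^2\}=12\kappa+O(1)\quad(v\mid\infty).
\end{equation}

The following lemma compares $\ell_v$ with $\lambda_v$.

\begin{lemma}\label{local}
There are constants $\eta_v\ge0$, depending only on $K$ and vanishing for $v\notin S_0$, such that the following statements hold for points of $E(K)\setminus\{O\}$.
\begin{enumerate}
\item $\ell_v(P)-\frac32\kappa_v-\eta_v\le\lambda_v(P)\le\ell_v(P)+\eta_v$.
\item If $v\notin S_0$ and the Tamagawa number at $v$ is $1$, then $\lambda_v(P)=\ell_v(P)$.
\item For $0<\delta<1$ one can partition $E(K)\setminus\{O\}$ into at most $7/\delta$ sets, so that distinct points $P,Q$ of the same set satisfy
\[
\lambda_v(P-Q)\ge\min\{\ell_v(P),\ell_v(Q)\}-\delta\kappa_v-\eta_v .
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Let $v$ be finite. Passing to a minimal equation changes $\kappa_v$ and $\ell_v$ by $O(1)$ if $v\in S_0$, and does not change them otherwise. So we may assume that the equation is minimal. For $\rho>1$, the points with $|x|_v\ge\rho$ form a subgroup together with $O$. Hence
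\begin{equation}\label{ultra}
\ell_v(P-Q)\ge\min\{\ell_v(P),\ell_v(Q)\}.
\end{equation}
On the subgroup $E_0(K_v)$ of points with non-singular reduction we have $\lambda_v=\ell_v$ by \cite[Theorem~VI.4.1]{Sil94}. This is (2). Tate's estimate \cite[Theorem~4.1]{Sil90} reads
\[
-\tfrac1{24}\log^+|j|_v\le\lambda_v(P)-\tfrac12\log^+|x(P)|_v\le\kappa_v,
\]
and gives (1).

Unless the reduction is split multiplicative, $E_0(K_v)$ has index at most $4$, and its cosets give the partition in (3). In the split multiplicative case write $E(K_v)=K_v^\times/q^\bbz$. The map $u\mapsto\ord_v(u)/\ord_v(q)$ is a homomorphism $b_v:E(K_v)\to\bbr/\bbz$. Taking its values in $[0,1)$, we have by \cite[Theorem~VI.4.2]{Sil94}
\begin{equation}\label{tate}
\lambda_v(P)=\ell_v(P)-6\kappa_v\,b_v(P)(1-b_v(P)).
\end{equation}
Cut $\bbr/\bbz$ into $\lceil6/\delta\rceil$ equal arcs. By \eqref{ultra} and \eqref{tate}, their preimages under $b_v$ give the partition in (3).

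Now let $v\mid\infty$. Let $z\in\bbc$ represent $P$, and put $b_v(P)=\operatorname{Im}z/\operatorname{Im}\tau_v\in\bbr/\bbz$. After replacing $P$ by $-P$ if necessary, we can take $|\operatorname{Re}z|\le\frac12$ and $b:=\operatorname{Im}z/\operatorname{Im}\tau_v\in[0,\frac12]$. With $u=e^{2\pi iz}$ and $q=e^{2\pi i\tau_v}$, \cite[Theorem~VI.3.4]{Sil94} gives
\[
\lambda_v(P)=\kappa_v(1-6b(1-b))-\log|1-u|-\sum_{n\ge1}\log|(1-q^nu)(1-q^nu^{-1})|.
\]
The sum is $O(1)$, because $|q^nu^{\pm1}|\le|q|^{n-1/2}$ and $|q|\le e^{-\pi\sqrt3}$. Also
\[
|1-u|\asymp\min\{1,|z|\}\asymp\min\{1,\|P\|_v\}.
\]
Thus \eqref{tate} holds up to $O(1)$. By the triangle inequality, \eqref{ultra} holds up to $\log2$. Statements (1) and (3) follow from these two facts.
\end{proof}

Put $c_1=1+\sum_vn_v\eta_v$.

\begin{lemma}\label{global}
We have $\hat h(Q)=\frac12h(Q)+O(\kappa)$ for $Q\in E(\overline K)\setminus\{O\}$, and $\ell(P)=\frac12h(P)+O(\kappa)$ for $P\in E(K)\setminus\{O\}$.
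\end{lemma}
\begin{proof}
By \cite[Theorem~1.1]{Sil90}, $\hat h(Q)-\frac12h(Q)=O(1+h(j)+h(\Delta))$, and this is $O(\kappa)$ by \eqref{size}. Summing Lemma~\ref{local}(1) over all places gives $\ell(P)=\hat h(P)+O(\kappa)$.
\end{proof}

\section{Spherical codes}\label{sec:codes}

Let $A(n,\theta)$ be the largest number of unit vectors in $\bbr^n$ with mutual angles at least $\theta$. For $0<\theta<\pi/2$ define $\beta(\theta)$ by
\[
\log\beta(\theta)=(1+a)\log(1+a)-a\log a,\qquad a=\frac{1-\sin\theta}{2\sin\theta}.
\]
The constant of the introduction is $\beta=\beta(\pi/3)$, so that $\log\beta=0.27823\ldots$.

\begin{theorem}[Kabatiansky--Levenshtein \cite{KL78}]\label{KL}
For $0<\theta<\pi/2$,
\[
\limsup_{n\to\infty}A(n,\theta)^{1/n}\le\beta(\theta).
\]
\end{theorem}

We need a version for points in a ball.

\begin{lemma}\label{ball}
For every $\epsilon>0$ there is $\delta\in(0,\frac1{10})$ with the following property. If $t>0$ and $X\subset\bbr^r$ satisfies $|x|^2\le(1+2\delta)t$ for all $x\in X$, and $|x-y|^2\ge(1-3\delta)t$ for all distinct $x,y\in X$, then $|X|\ll_\epsilon(\beta+\epsilon)^r$.
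\end{lemma}
\begin{proof}
Let $R^2=(1+2\delta)t$. The map $x\mapsto(x,\sqrt{R^2-|x|^2})$ sends $X$ to the sphere of radius $R$ in $\bbr^{r+1}$ and does not decrease distances. So $|X|\le A(r+1,\theta)$, where $4\sin^2(\theta/2)=(1-3\delta)/(1+2\delta)$. As $\delta\to0$ we have $\theta\to\pi/3$, and Theorem~\ref{KL} applies.
\end{proof}

For curves with a torsion point we shall use a covering bound instead.

\begin{theorem}[Rogers \cite{Rog63}]\label{rogers}
Let $R>1$ and $\epsilon>0$. A ball of radius $R$ in $\bbr^r$ can be covered by $O_{R,\epsilon}((R+\epsilon)^r)$ balls of radius $1$.
\end{theorem}

Both results will be applied in the Euclidean space $E(K)\otimes\bbr\cong\bbr^r$, with squared norm $\hat h$.

\section{Bound for points of comparable height}\label{sec:shell}

In Sections~\ref{sec:shell}--\ref{sec:large}, $S$ is a finite set of places containing $S_0$, $s=|S|$, and $E(\cO_S)$ is the set of $S$-integral solutions of the equation of Lemma~\ref{model}. Fix $0<\delta<\frac1{10}$ and put
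\[
t_0=\max\{\kappa,c_1/\delta\}.
\]
A \emph{shell} is a set
\[
\Sigma(t)=\{P\in E(\cO_S)\mid t\le\ell(P)\le(1+\delta)t\},\qquad t\ge t_0 .
\]
The effect of the component groups outside $S$ is measured by
\[
\Phi(P)=\sum_{v\notin S}n_v(\ell_v(P)-\lambda_v(P))\ge0,\qquad\Phi(O)=0 .
\]

The next lemma is the gap principle.

\begin{lemma}\label{gap}
A shell $\Sigma(t)$ can be partitioned into at most $(60/\delta^2)^s$ sets, called cells, such that all $P$ and all $Q\ne P$ in a common cell satisfy
\[
\hat h(P)\le(1+2\delta)t-\Phi(P),\qquad \hat h(P-Q)\ge(1-3\delta)t-\Phi(P-Q).
\]
\end{lemma}
\begin{proof}
Lemma~\ref{local}(1) gives $\hat h(P)\le\ell(P)+c_1-\Phi(P)$. Since $c_1\le\delta t$, the first inequality holds on the whole shell.

To $P\in\Sigma(t)$ attach the vector
\[
\left(\left\lfloor\frac{s\,n_v\ell_v(P)}{\delta t}\right\rfloor\right)_{v\in S}.
\]
Its entries are non-negative integers with sum at most $2s/\delta$. So it takes at most $\binom{\lfloor2s/\delta\rfloor+s}{s}\le(3e/\delta)^s$ values. Put two points in the same cell if they have the same vector and, for every $v\in S$, lie in the same set of Lemma~\ref{local}(3). There are at most $(21e/\delta^2)^s\le(60/\delta^2)^s$ cells.

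Let $P\ne Q$ lie in one cell. For $v\in S$,
\[
n_v\lambda_v(P-Q)\ge n_v\ell_v(P)-\delta t/s-\delta n_v\kappa_v-n_v\eta_v .
\]
For $v\notin S$ we have $\ell_v(P-Q)\ge\kappa_v=\ell_v(P)$, because $P$ is $S$-integral. Summing over all places,
\[
\hat h(P-Q)+\Phi(P-Q)\ge\ell(P)-\delta t-\delta\kappa-c_1\ge(1-3\delta)t. \qedhere
\]
\end{proof}

\begin{proposition}\label{shell}
Let $\epsilon>0$ and take $\delta$ from Lemma~\ref{ball}. If all Tamagawa numbers outside $S$ equal $1$, then every shell satisfies
\[
|\Sigma(t)|\ll_\epsilon(60/\delta^2)^s(\beta+\epsilon)^r .
\]
\end{proposition}
\begin{proof}
By Lemma~\ref{local}(2), $\Phi=0$. By Lemma~\ref{gap}, each cell injects into $E(K)\otimes\bbr$, and its image satisfies the hypotheses of Lemma~\ref{ball}.
\end{proof}

\section{Diophantine approximation}

The goal of this section is Proposition~\ref{chain}, which excludes long sequences of integral points with rapidly growing heights. No condition is imposed on their directions in $E(K)\otimes\bbr$ or on their classes modulo $2E(K)$.

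Let $\bd=(d_1,\dots,d_m)$ be a tuple of positive integers and $|\bd|=d_1+\dots+d_m$. Consider polynomials of degree at most $d_i$ in $X_i$. For $\alpha\in\mathbb P^1(\overline\bbq)^m$, each such polynomial has a unique expansion
\begin{equation}\label{expansion}
F=\sum_{0\le j_i\le d_i}F_{\mathbf j,\alpha}\prod_{i=1}^mM_{i,j_i},\qquad
M_{i,j}=\begin{cases}(X_i-\alpha_i)^j&\text{if }\alpha_i\ne\infty,\\ X_i^{d_i-j}&\text{if }\alpha_i=\infty.\end{cases}
\end{equation}
The \emph{index} of $F\neq 0$ at $\alpha$ is the least value of $\sum_ij_i/d_i$ with $F_{\mathbf j,\alpha}\ne0$. For $F$ with integer coefficients, $\|F\|$ is the largest of their absolute values.

We use the following case of \cite[Theorem~3]{Eve95}, in which the parameter $\varepsilon$ of that theorem equals $1$.

\begin{theorem}[Evertse]\label{roth}
Let $m\ge2$ and $d_i/d_{i+1}\ge2m^3$ for $1\le i<m$. Let $0\ne F\in\bbz[X_1,\dots,X_m]$ have degree at most $d_i$ in $X_i$. Suppose that $\xi\in\overline\bbq^m$ satisfies
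\[
d_ih(\xi_i)>(3m^3)^m\bigl(2|\bd|+\log\|F\|\bigr),\qquad1\le i\le m .
\]
Then the index of $F$ at $\xi$ is less than $1$.
\end{theorem}

The heights in \cite{Eve95} are defined with Euclidean norms. The second copy of $|\bd|$ above absorbs the difference. The classical form of Roth's lemma, whose constants are doubly exponential in $m$, would be too weak for us.

We also use Siegel's lemma in the following form \cite[Lemme~1.3.1]{Wal74}.

\begin{lemma}\label{siegel}
Consider $M$ homogeneous linear equations in $N$ unknowns. Suppose that the coefficients are integers of a number field of degree $n$ and have house at most $R$, where $R\ge1$. If $N\ge2nM$, there is a non-zero solution in $\bbz^N$ with entries of absolute value at most $3NR$.
\end{lemma}

Let $e_1,e_2,e_3$ be the roots of $f$. By \eqref{size}, the numbers $e_i$ and $f'(e_i)$ are algebraic integers of house at most $e^{O(\kappa)}$. Let $L$ be the field generated over $K$ by all points $Q$ with $2Q\in E(K)$. The Kummer pairing embeds $\operatorname{Gal}(L/K(E[2]))$ in $\operatorname{Hom}(E(K)/2E(K),E[2])$. Hence
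\begin{equation}\label{degree}
[L:K]\le6\cdot4^{r+2}.
\end{equation}
For a place $w$ of $L$ and $\xi\in L$ put
\[
\rho_w(\xi,e_i)=\min\{1,|\xi-e_i|_w\},\qquad\rho_w(\xi,\infty)=\max\{1,|\xi|_w\}^{-1}.
\]

\begin{lemma}\label{halve}
There are numbers $\mu_v\ge0$ with $\sum_vn_v\mu_v\ll\kappa$ for which the following holds. Let $P\in E(K)\setminus\{O\}$, $2Q=P$ and $\xi=x(Q)$. Then
\[
h(\xi)=\tfrac14h(P)+O(\kappa),
\]
and for every place $w\mid v$ of $L$ there is $\alpha\in\{e_1,e_2,e_3,\infty\}$ such that
\[
\log\rho_w(\xi,\alpha)\le\mu_v-\log^+|x(P)|_v .
\]
\end{lemma}
\begin{proof}
The first claim follows from Lemma~\ref{global} and $\hat h(P)=4\hat h(Q)$. In partial fractions, the duplication formula is
\[
4x(P)=\frac{f'(\xi)^2}{f(\xi)}-8\xi=\xi+\sum_{i=1}^3\frac{f'(e_i)}{\xi-e_i}.
\]
The second claim is trivial if $|x(P)|_v\le1$, so assume the contrary. One of the four terms on the right has absolute value at least $|4x(P)|_v$ if $v\nmid\infty$, and at least $|x(P)|_v$ if $v\mid\infty$. Let $\alpha$ be the pole of that term. The claim then holds with $\mu_v=-\log|4|_v$ for $v\nmid\infty$, and with $\mu_v=O(\kappa)$ for $v\mid\infty$.
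\end{proof}

A point $P\in E(\cO_S)$ satisfies $h(P)=\sum_{v\in S}n_v\log^+|x(P)|_v$. If $h(P)>0$, we define its \emph{approximation class}, in the manner of Mahler, to be the vector $(\gamma_v)_{v\in S}$ with
\[
\gamma_v=\frac1{10s}\left\lfloor\frac{10s\,n_v\log^+|x(P)|_v}{h(P)}\right\rfloor .
\]
There are at most $\binom{11s}{s}\le2^{11s}$ classes, and
\begin{equation}\label{class}
n_v\log^+|x(P)|_v\ge\gamma_vh(P),\qquad\sum_{v\in S}\gamma_v\ge0.9 .
\end{equation}
Finally put
\[
m=\left\lceil50\log\bigl(1152\,[K:\bbq]\,s\,4^r\bigr)\right\rceil,\qquad h_0=c_2(3m^3)^m\kappa,
\]
where $c_2$ is sufficiently large in terms of $K$. Note that $100\le m\ll r+\log(2s)$.

\begin{proposition}\label{chain}
No approximation class contains points $P_1,\dots,P_m\in E(\cO_S)$ with
\[
h(P_1)\ge h_0,\qquad h(P_{i+1})\ge4m^3h(P_i)\quad(1\le i<m).
\]
\end{proposition}
\begin{proof}
Suppose that such points exist. Put $h_i=h(P_i)$, choose $Q_i$ with $2Q_i=P_i$, and let $\xi_i=x(Q_i)\in L$. Take a real number $D\ge100h_m$ and put $d_i=\lceil D/h_i\rceil$. Then
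\begin{equation}\label{degrees}
D\le d_ih_i\le1.01D,\qquad\frac{d_i}{d_{i+1}}\ge2m^3,\qquad\kappa|\bd|\le2\kappa d_1\le\frac{3D}{c_2(3m^3)^m}.
\end{equation}
For each place $w$ of $L$ above $S$ and each $i$, let $\alpha_{w,i}$ be the point given by Lemma~\ref{halve} for $\xi_i$. This defines points $\alpha_w\in\{e_1,e_2,e_3,\infty\}^m$. By \eqref{degree} there are at most $96\,s\,4^r$ of them.

\emph{Step 1: the auxiliary polynomial.}
We look for $F\in\bbz[X_1,\dots,X_m]$, of degree at most $d_i$ in $X_i$, with index at least $0.4m$ at every $\alpha_w$. The number of unknown coefficients is $N=\prod_i(d_i+1)\le2^{|\bd|}$.

If $j_i$ is uniformly distributed on $\{0,\dots,d_i\}$, then $j_i/d_i$ lies in $[0,1]$ and has mean $\frac12$. By Hoeffding's inequality, at most $e^{-m/50}N$ tuples $\mathbf j$ satisfy $\sum_ij_i/d_i<0.4m$. So we have to solve
\[
M\le96\,s\,4^re^{-m/50}N\le\frac N{12[K:\bbq]}
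\]
equations $F_{\mathbf j,\alpha_w}=0$. Their non-zero coefficients are products of binomial coefficients and powers of $e_1,e_2,e_3$. They are integers of $K(E[2])$, a field of degree at most $6[K:\bbq]$, and have house at most $e^{O(\kappa|\bd|)}$. Lemma~\ref{siegel} gives a solution $F\ne0$ with
\[
\log\|F\|\ll\kappa|\bd| .
\]

\emph{Step 2: non-vanishing.}
By Lemma~\ref{halve} and \eqref{degrees}, for $c_2$ large we have
\begin{equation}\label{xi}
0.24D\le d_ih(\xi_i)\le0.26D .
\end{equation}
On the other hand, $(3m^3)^m(2|\bd|+\log\|F\|)\ll D/c_2$. So Theorem~\ref{roth} applies when $c_2$ is large. It gives integers $k_i\ge0$ with $\sum_ik_i/d_i<1$ such that
\[
G=\frac1{k_1!\cdots k_m!}\frac{\partial^{k_1+\dots+k_m}F}{\partial X_1^{k_1}\cdots\partial X_m^{k_m}}
\]
does not vanish at $\xi=(\xi_1,\dots,\xi_m)$.

The polynomial $G$ has integer coefficients and $\log\|G\|\ll\kappa|\bd|$. We continue to expand it with respect to $\bd$. Differentiation sends $M_{i,j}$ to a multiple of $M_{i,j-1}$ if $\alpha_i\neq\infty$, and to a multiple of $M_{i,j+1}$ if $\alpha_i=\infty$. Hence the index of $G$ at every $\alpha_w$ is at least $0.4m-1\ge0.39m$.

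\emph{Step 3: local estimates.}
Let $\varepsilon_v=1$ for $v\mid\infty$ and $\varepsilon_v=0$ otherwise. At any place $w\mid v$ of $L$ we have the trivial bound
\begin{equation}\label{trivial}
\log|G(\xi)|_w\le\sum_id_i\log^+|\xi_i|_w+O(\varepsilon_v\kappa|\bd|).
\end{equation}
For $v\in S$ we use the expansion \eqref{expansion} of $G$ at $\alpha_w$. Its coefficients are algebraic integers of house at most $e^{O(\kappa|\bd|)}$. Whether or not $\alpha_{w,i}$ is finite,
\[
\log|M_{i,j}(\xi_i)|_w\le d_i\log^+|\xi_i|_w+j\log\rho_w(\xi_i,\alpha_{w,i})+O(\varepsilon_v\kappa d_i).
\]
For every $\mathbf j$ occurring in the expansion, Lemma~\ref{halve}, \eqref{class} and \eqref{degrees} give
\[
\sum_ij_i\log\rho_w(\xi_i,\alpha_{w,i})\le\mu_v|\bd|-\frac{\gamma_v}{n_v}\sum_i\frac{j_i}{d_i}\,d_ih_i\le\mu_v|\bd|-\frac{\gamma_v}{n_v}\,0.39\,mD .
\]
Therefore, for $w\mid v$ with $v\in S$,
\begin{equation}\label{gain}
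\log|G(\xi)|_w\le\sum_id_i\log^+|\xi_i|_w-\frac{\gamma_v}{n_v}\,0.39\,mD+\mu_v|\bd|+O(\varepsilon_v\kappa|\bd|).
\end{equation}

\emph{Step 4: the product formula.}
Use \eqref{gain} above $S$ and \eqref{trivial} elsewhere, multiply by $n_w$, and sum. Since $\sum_{w\mid v}n_w=n_v$ and $G(\xi)\ne0$, we find from \eqref{class}, \eqref{degrees} and \eqref{xi} that
\[
0\le0.26\,mD-0.9\cdot0.39\,mD+O(D/c_2).
\]
The right-hand side is negative for $c_2$ large. This contradiction completes the proof.
\end{proof}

\section{Bound for the number of shells}\label{sec:large}

We split $E(\cO_S)$ into three sets:
\begin{align*}
E(\cO_S)_{\rm small}&=\{P\mid\ell(P)<t_0\},\\
E(\cO_S)_{\rm medium}&=\{P\mid\ell(P)\ge t_0,\ h(P)<h_0\},\\
E(\cO_S)_{\rm large}&=\{P\mid\ell(P)\ge t_0,\ h(P)\ge h_0\}.
\end{align*}
The following proposition needs no hypothesis on the reduction of $E$ outside $S$.

\begin{proposition}\label{cover}
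Apart from $O_\delta(1)$ points, $E(\cO_S)$ is covered by $O(\delta^{-1}2^{11s}m\log m)$ shells.
\end{proposition}
\begin{proof}
If $P$ is small, then $\kappa\le\ell(P)<t_0$, so $t_0=c_1/\delta$. Lemma~\ref{global} gives $h(P)\ll1/\delta$. By Northcott's theorem there are $O_\delta(1)$ possible values of $x(P)$.

If $P$ is medium, then Lemma~\ref{global} gives $t_0\le\ell(P)\le h_0$. Since $\log(h_0/t_0)\le\log(h_0/\kappa)\ll m\log m$, the medium points lie in $O(\delta^{-1}m\log m)$ shells.

Now consider the large points in one approximation class. Choose $P_1$ among them of least height. Having chosen $P_i$, choose $P_{i+1}$ of least height subject to $h(P_{i+1})\ge4m^3h(P_i)$, if there is one. By Proposition~\ref{chain}, fewer than $m$ points are chosen. So the heights $h(P)$ in this class lie in fewer than $m$ intervals of the form $[a,4m^3a]$. For large points, Lemma~\ref{global} gives $h(P)/3\le\ell(P)\le h(P)$. Hence each interval accounts for $O(\delta^{-1}\log m)$ shells. There are at most $2^{11s}$ classes.
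\end{proof}

\begin{proof}[Proof of Theorem~\ref{pointwise}]
Let $S'$ be the union of $S$, $S_0$ and the $w(\cE)$ exceptional primes, and let $s=|S'|$. Then $s\ll|S|+w(\cE)$. Outside $S'$, both $\cE$ and the equation of Lemma~\ref{model} are minimal. So they have the same $S'$-integral points. The Tamagawa numbers outside $S'$ equal $1$.

Apply Propositions~\ref{shell} and~\ref{cover} to $S'$, with $\epsilon/2$ in place of $\epsilon$. This gives
\[
|\cE(\cO_S)|\ll_\epsilon(2^{11}\cdot60/\delta^2)^s\,(m\log m)\,(\beta+\epsilon/2)^r .
\]
Since $m\ll r+\log(2s)$, the theorem follows.
\end{proof}

\section{Bound for curves with a point of order two or three}

In this section $K=\bbq$. Write the equations in $\cF_1(N)$ as follows, and define a polynomial $g$ in each case:
\[
\begin{array}{llll}
N=2: & y^2=x^3+ax^2+bx, & \Delta=16b^2(a^2-4b), & g=b(a^2-4b),\\[2pt]
N=3: & y^2+axy+by=x^3, & \Delta=b^3(a^3-27b), & g=b(a^3-27b).
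\end{array}
\]
A typical prime factor of $b$ contributes to $w(\cE)$, so Theorem~\ref{pointwise} is too weak on average. We do not subdivide at these primes. Instead we average over pairs of points, as Hindry and Silverman do in \cite{HS88}.

\begin{proposition}\label{torsion}
Let $N\in\{2,3\}$, $\beta_N=(1+\sqrt N)^{1/2}$ and $\epsilon>0$. There is $C=C(\epsilon)$ such that every $\cE\in\cF_1(N)$ of rank $r$ satisfies
\[
|\cE(\bbz_S)|\le C^{|S|+\omega_2(g(a,b))}(\beta_N+\epsilon)^r .
\]
\end{proposition}
\begin{proof}
Add to $S$ the places of $S_0$ and the primes whose square divides $g(a,b)$. Outside $S$ the equation $\cE$ is minimal, so we may pass to the equation of Lemma~\ref{model}. By Proposition~\ref{cover} and Lemma~\ref{gap}, it is enough to show that, for $\delta$ small in terms of $\epsilon$, each cell of a shell $\Sigma(t)$ has $O_\epsilon((\beta_N+\epsilon/2)^r)$ points.

Let $\mathcal P$ be the set of primes $p\notin S$ dividing $b$. At the other primes outside $S$ we have $\ord_p\Delta\le1$, so they do not contribute to $\Phi$. If $p\in\mathcal P$, then $p\nmid a$ and $p^2\nmid b$, so the reduction has type $I_N$. Formula \eqref{tate}, applied over the unramified quadratic extension of $\bbq_p$, gives a homomorphism $b_p:E(\bbq)\to\frac1N\bbz/\bbz$ such that
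\[
\Phi(P)=\sum_{\substack{p\in\mathcal P\\ b_p(P)\ne0}}u_p,\qquad u_p=\frac{N-1}{2N}\log p .
\]
Put $U=\sum_{p\in\mathcal P}u_p$. If $\mathcal P\ne\emptyset$, then $a\ne0$, and $j$ is a fixed rational function of degree $N+1$ in $z=b/a^N$. It is $256(1-3z)^3/(z^2(1-4z))$ for $N=2$, and $(1-24z)^3/(z^3(1-27z))$ for $N=3$. By \eqref{size},
\[
\sum_{p\in\mathcal P}\log p\le h(z)=\frac{h(j)}{N+1}+O(1)\le\frac{12\kappa}{N+1}+O(1).
\]
For both values of $N$ we have $\frac{N-1}{2N}\cdot\frac{12}{N+1}=1$. As $t\geq t_0$, it follows that
\begin{equation}\label{U}
U\le\kappa+O(1)\le(1+O(\delta))t .
\end{equation}

Divide the cell into $O(1/\delta)$ sets $X$, on each of which $\theta t\le\Phi(P)<(\theta+\delta)t$ for some $\theta\ge0$. By \eqref{U}, $\theta\le1+O(\delta)$. By Lemma~\ref{gap},
\begin{equation}\label{radius}
\hat h(P)\le(1-\theta+2\delta)t,\qquad P\in X .
\end{equation}

Let $Y\subset X$ have at least $1/\delta$ elements, and let $P,Q$ be independent uniformly distributed elements of $Y$. Let $\theta_p$ be the probability that $b_p(P)\ne0$. Then $b_p(P)=b_p(Q)$ with probability at least $(1-\theta_p)^2+\theta_p^2/(N-1)$. Moreover $\sum_pu_p\theta_p=\mathbb E\,\Phi(P)=(\theta+O(\delta))t$. The Cauchy--Schwarz inequality and \eqref{U} now give
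\[
\mathbb E\,\Phi(P-Q)\le\sum_pu_p\Bigl(2\theta_p-\frac N{N-1}\theta_p^2\Bigr)\le\Bigl(2\theta-\frac N{N-1}\theta^2+O(\delta)\Bigr)t .
\]
The probability that $P=Q$ is at most $\delta$. So Lemma~\ref{gap} yields
\[
\mathbb E\,\hat h(P-Q)\ge(q(\theta)-O(\delta))t,\qquad q(\theta)=(1-\theta)^2+\frac{\theta^2}{N-1}\ge\frac1N .
\]
If $Y$ maps into a ball of radius $\rho$ in $E(\bbq)\otimes\bbr$, then $\mathbb E\,\hat h(P-Q)\le2\rho^2$. Hence there is a radius $\rho$, with $\rho^2=(\frac12q(\theta)-O(\delta))t$, such that fewer than $1/\delta$ points of $X$ map into any ball of radius $\rho$.

Finally, writing $y=1-\theta$ and using $Ny^2+1\ge2\sqrt Ny$, we get
\[
q(\theta)=\frac{Ny^2-2y+1}{N-1}\ge\frac{2y}{1+\sqrt N}.
\]
By \eqref{radius}, $X$ therefore maps into a ball of radius $(\beta_N+O(\delta))\rho$. Theorem~\ref{rogers} gives $|X|\ll_\epsilon(\beta_N+\epsilon/2)^r$ once $\delta$ is small enough.
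\end{proof}

\section{Bound for the moments}

It remains to average. The factor coming from the local conditions is handled by a standard divisor argument, and the final use of H\"older's inequality is as in \cite{AH}.

\begin{lemma}\label{average}
Let $0\ne g\in\bbz[X_1,\dots,X_n]$ be squarefree in $\bbq[X_1,\dots,X_n]$. Let $\nu_1,\dots,\nu_n\ge1$ and $z\ge1$. Put
\[
\mathcal B(Y)=\{a\in\cO_K^n\mid|a_i|_v\le Y^{\nu_i}\text{ for all }i\text{ and all }v\mid\infty\}.
\]
Then, for $Y\ge2$,
\[
\sum_{a\in\mathcal B(Y),\ g(a)\ne0}z^{\omega_2(g(a))}\ll_{g,\nu,z}|\mathcal B(Y)| .
\]
\end{lemma}
\begin{proof}
In this proof all constants may depend on $g$ and $\nu$. The norm of $g(a)$ is at most $Y^{O(1)}$. So $O(1)$ of the primes counted by $\omega_2(g(a))$ have norm above $Y^{1/4}$. Multiply the others together in blocks, closing a block as soon as its norm exceeds $Y^{1/4}$. This produces $O(1)$ ideals of norm at most $Y^{1/2}$. Consequently there are a constant $c$ and a squarefree ideal $\fd$ with
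\[
\fd^2\mid g(a),\qquad\Nm\fd\le Y^{1/2},\qquad\omega_2(g(a))\le c+c\,\omega(\fd).
\]

The ideal $\fd^2$ contains the positive integer $(\Nm\fd)^2\le Y$. So each residue class modulo $\fd^2$ contains $O(|\mathcal B(Y)|(\Nm\fd)^{-2n})$ elements of $\mathcal B(Y)$.

Let $q=\Nm\fp$. Since $g$ is squarefree, the hypersurface $g=0$ has $O(q^{n-1})$ smooth points and $O(q^{n-2})$ singular points modulo $\fp$. A smooth point lifts to $q^{n-1}$ zeros modulo $\fp^2$, and a singular point to at most $q^n$. So the proportion of zeros modulo $\fp^2$ is at most $c'q^{-2}$ for a constant $c'$. The sum in the lemma is therefore
\[
\ll z^c\,|\mathcal B(Y)|\prod_\fp\Bigl(1+\frac{c'z^c}{(\Nm\fp)^2}\Bigr),
\]
and the product converges.
\end{proof}

We quote the following results on Selmer groups.

\begin{theorem}\label{selmer}
The $n$-Selmer group has bounded average size in each of the following cases.
\begin{enumerate}
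\item $n=5$, for the isomorphism classes of elliptic curves over $K$, ordered by the height $\widetilde H=H(A,B)/\Nm\fa(A,B)$ \cite{BS13,BSW26}.
\item $n=3$ for $\cF_1$ and $\cF_1(2)$, and $n=2$ for $\cF_2$ and $\cF_1(3)$ \cite[Theorem~1.1]{BH22}.
\item $n=2$ for $\mathcal M$ \cite{Rut13,Alp21}.
\end{enumerate}
In particular, $n^r$ has bounded average in each case.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{main}]
By the unit theorem, every element of $\cF_K(T)$ has a representative in the box $\mathcal B(Y)$ with $(\nu_1,\nu_2)=(4,6)$ and $Y\asymp T^{1/[K:\bbq]}$. This box has $\asymp T^{10}$ elements. Conversely, there are $\gg T^{10}$ non-singular pairs $(A,B)$ with $H(A,B)\le T$ and $|B|_v\asymp Y^6$ for all $v\mid\infty$, and each equivalence class contains $O(1)$ of them. So $|\cF_K(T)|\asymp T^{10}$.

We have $w(\cE)\le\omega_2(\Delta)$, and $\Delta=-16(4A^3+27B^2)$ is a squarefree polynomial. Lemma~\ref{average} gives
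\begin{equation}\label{avw}
\sum_{\cE\in\cF_K(T)}z^{w(\cE)}\ll_zT^{10},\qquad z\ge1 .
\end{equation}

An element of $\cF_K(T)$ is determined by its isomorphism class and by the integral ideal $\fa=\fa(A,B)$, and that class has $1\le\widetilde H\le T/\Nm\fa$. Every isomorphism class has a model with $\Nm\fa\ll1$, so there are $O(V^{10})$ classes with $\widetilde H\le V$. By Theorem~\ref{selmer}(1),
\begin{equation}\label{avr}
\sum_{\cE\in\cF_K(T)}5^{r}\ll\sum_\fa(T/\Nm\fa)^{10}\ll T^{10}.
\end{equation}

Since $\beta^k<5$, we can choose $\epsilon>0$ and $p>1$ with $(\beta+\epsilon)^{kp}=5$. Let $1/p+1/p'=1$. By Theorem~\ref{pointwise} and H\"older's inequality,
\[
\sum_{\cE\in\cF_K(T)}|\cE(\cO_S)|^k\le C^{k|S|}\Bigl(\sum_{\cE\in\cF_K(T)}5^r\Bigr)^{1/p}\Bigl(\sum_{\cE\in\cF_K(T)}C^{kp'w(\cE)}\Bigr)^{1/p'}.
\]
By \eqref{avw} and \eqref{avr}, this is $O_k(C^{k|S|}|\cF_K(T)|)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{families}]
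In each family, the equations of bounded height fill a positive proportion of a box $\mathcal B(Y)$. (In $\cF_2$ we eliminate $a_2''$.) Suppose that we have a bound
\begin{equation}\label{shape}
|\cE(\bbz_S)|\ll_{S,\epsilon}C^{\omega_2(g(a))}(\beta_*+\epsilon)^r
\end{equation}
with $C=C(\epsilon)$ and a squarefree polynomial $g$, and that $n^r$ has bounded average. Then Lemma~\ref{average} and H\"older's inequality bound the $k$-th moment for $k<\log n/\log\beta_*$, exactly as above.

For $\cF_1$ and $\cF_2$ take $g=\Delta$. As a polynomial in $a_3$, it has degree $4$ and leading coefficient $-27$. Both families contain the equations $y^2+a_3y=x^3-x$, for which $\Delta=64-27a_3^4$ has distinct roots. So $g$ is squarefree, and Theorem~\ref{pointwise} gives \eqref{shape} with $\beta_*=\beta$.

For $\mathcal M$ take $g=a_6$. If $p\ge5$ divides $a_6$ exactly once, the equation is minimal at $p$ and has reduction type $II$, with Tamagawa number $1$. So $w(\cE)\le\omega_2(a_6)+2$, and again \eqref{shape} holds with $\beta_*=\beta$.

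For $\cF_1(N)$, Proposition~\ref{torsion} gives \eqref{shape} with $\beta_*=\beta_N$.

The theorem now follows from Theorem~\ref{selmer} and the values
\[
\frac{\log3}{\log\beta}=3.948\ldots,\quad\frac{\log2}{\log\beta}=2.491\ldots,\quad\frac{\log3}{\log\beta_2}=2.492\ldots,\quad\frac{\log2}{\log\beta_3}=1.379\ldots.\qedhere
\]
\end{proof}

\begin{thebibliography}{99}

\bibitem{Alp14} L. Alp\"oge, \emph{The average number of integral points on elliptic curves is bounded}, arXiv:1412.1047.

\bibitem{Alp21} L. Alp\"oge, \emph{Quadrics in arithmetic statistics}, arXiv:2110.03947.

\bibitem{AH} L. Alp\"oge and W. Ho, \emph{The second moment of the number of integral points on elliptic curves is bounded}, arXiv:1807.03761.

\bibitem{BH22} M. Bhargava and W. Ho, \emph{On average sizes of Selmer groups and ranks in families of elliptic curves having marked points}, arXiv:2207.03309.

\bibitem{BS13} M. Bhargava and A. Shankar, \emph{The average size of the $5$-Selmer group of elliptic curves is $6$, and the average rank is less than $1$}, arXiv:1312.7859.

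\bibitem{BSW26} M. Bhargava, A. Shankar and X. Wang, \emph{Geometry-of-numbers methods over global fields II: Coregular representations}, arXiv:2604.16978.

\bibitem{BP88} E. Bombieri and A. J. van der Poorten, \emph{Some quantitative results related to Roth's theorem}, J. Austral. Math. Soc. Ser. A \textbf{45} (1988), 233--248.

\bibitem{Eve95} J.-H. Evertse, \emph{An explicit version of Faltings' Product Theorem and an improvement of Roth's lemma}, Acta Arith. \textbf{73} (1995), 215--248.

\bibitem{GS95} R. Gross and J. H. Silverman, \emph{$S$-integer points on elliptic curves}, Pacific J. Math. \textbf{167} (1995), 263--288.

\bibitem{HV06} H. A. Helfgott and A. Venkatesh, \emph{Integral points on elliptic curves and $3$-torsion in class groups}, J. Amer. Math. Soc. \textbf{19} (2006), 527--550.

\bibitem{HS88} M. Hindry and J. H. Silverman, \emph{The canonical height and integral points on elliptic curves}, Invent. Math. \textbf{93} (1988), 419--450.

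\bibitem{KL78} G. A. Kabatiansky and V. I. Levenshtein, \emph{Bounds for packings on a sphere and in space}, Problems Inform. Transmission \textbf{14} (1978), 1--17.

\bibitem{Rog63} C. A. Rogers, \emph{Covering a sphere with spheres}, Mathematika \textbf{10} (1963), 157--164.

\bibitem{Rut13} S. Ruth, \emph{A bound on the average rank of $j$-invariant zero elliptic curves}, Ph.D. thesis, Princeton University, 2013.

\bibitem{Sil87} J. H. Silverman, \emph{A quantitative version of Siegel's theorem: integral points on elliptic curves and Catalan curves}, J. Reine Angew. Math. \textbf{378} (1987), 60--100.

\bibitem{Sil90} J. H. Silverman, \emph{The difference between the Weil height and the canonical height on elliptic curves}, Math. Comp. \textbf{55} (1990), 723--743.

\bibitem{Sil94} J. H. Silverman, \emph{Advanced Topics in the Arithmetic of Elliptic Curves}, Graduate Texts in Mathematics 151, Springer, 1994.

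\bibitem{Wal74} M. Waldschmidt, \emph{Nombres transcendants}, Lecture Notes in Mathematics 402, Springer, 1974.

\end{thebibliography}

\end{document}
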